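\documentclass[11pt]{article}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\cl}{\mathscr{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}{\widetilde{\nabla}}
\newcommand{\esc}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}

\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{obs}[teo]{Remark}

\begin{document}

\title{Sharp existence results for the Dirichlet and Plateau problems for
surfaces of prescribed mean curvature in Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a three-dimensional Hadamard manifold and let $H$ be a function on
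$M$ with $|H|\le H_0$. We prove that the Dirichlet problem for the parametric
prescribed mean curvature equation on the disk has a solution whenever
$H_0^2E\le\pi$, where $E$ is the energy of the harmonic extension of the boundary
data. The constant $\pi$ is optimal. It replaces the constant $2\pi/3$ obtained
by Steffen in 1976, and the result is new even for constant $H$ in $\R^3$. We
also prove that, if the sectional curvature is at most $-c^2\le0$, every smooth
Jordan curve of length $L$ with $(H_0^2-c^2)L^2<4\pi^2$ spans a disk of mean
curvature $H$. This is optimal as well. Finally, we show that the expected
analogue for the Plateau problem, with $E$ replaced by the least spanning area,
is false in the class of disks of area at most $\Lambda/H^2$, for every
$\Lambda<6\pi$.
\end{abstract}

\section{Introduction}

Throughout the paper $M$ is an oriented Hadamard manifold of dimension three and
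$\D\subset\R^2$ is the open unit disk. Given a bounded function $H$ on $M$, we
look for maps $u:\cD\to M$ such that
\begin{equation}\label{Hsys}
\tau(u):=\nabla_xu_x+\nabla_yu_y=2H(u)\,u_x\times u_y\quad\text{in }\D.
\end{equation}
When $u$ is conformal, that is, $|u_x|=|u_y|$ and $\esc{u_x}{u_y}=0$, this says
that $u$ has mean curvature $H$ away from its branch points. We write
\[
e=e(u)=\tfrac12\left(|u_x|^2+|u_y|^2\right),\qquad
E(u;G)=\int_Ge,\qquad E(u)=E(u;\D).
\]
One always has $|u_x\times u_y|\le e$, and $E(u)$ is the area of $u$ if $u$ is
conformal.

There are two classical boundary value problems for \eqref{Hsys}. In the
\emph{Dirichlet problem} one prescribes $u=\varphi$ on $\partial\D$. We denote by
$h$ the harmonic map with these boundary values. It exists, is unique and
minimizes the energy \cite{HKW}. In the \emph{Plateau problem} one prescribes an
oriented Jordan curve $\Gamma$, and asks for a conformal solution of finite area,
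continuous on $\cD$, which maps $\partial\D$ monotonically onto $\Gamma$
preserving the orientation. We denote by $a(\Gamma)$ the least area of a disk
spanning $\Gamma$.

For graphs, sharp solvability criteria are available. Serrin \cite{Serrin} found
the exact condition on a Euclidean domain under which all boundary data are
attained. Alvarez and Sa Earp \cite{ASE1,ASE2} carried his criterion over to
Riemannian products and showed that it remains sharp over Hadamard manifolds.
These criteria require a pointwise lower bound for the curvature of the boundary
and a restriction on $\nabla H$. Here we ask for sharp criteria when the surface
need not be a graph and nothing is known about $H$ except its size.

The parametric theory for $H\neq0$ begins with Heinz \cite{Heinz54}. Hildebrandt
\cite{Hildebrandt}, and in manifolds Hildebrandt--Kaul \cite{HK} and Gulliver
\cite{Gulliver}, obtained solutions when the boundary lies in a ball whose
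boundary is more curved than $H$. Wente \cite{Wente} discovered that it is enough
for the energy to be small, however large the diameter of the boundary may be.
The best form of his theorem known to us is the following one. See \cite{DS} for
its Riemannian version and \cite{Steffen99,Struwe} for surveys.

\begin{teo}[Steffen \cite{Steffen76}]\label{T_Steffen}
Let $M=\R^3$ and $|H|\le H_0$. The Dirichlet problem has a solution if
$H_0^2E(h)<2\pi/3$. The Plateau problem has a solution, of area at most
$5a(\Gamma)$, if $H_0^2a(\Gamma)<2\pi/3$.
\end{teo}

In the opposite direction there is a well-known obstruction (see
Remark~\ref{R_sharp}).

\begin{teo}[Heinz \cite{Heinz69}]\label{T_Heinz}
Let $M=\R^3$, let $H$ be constant, and let the boundary data be a round circle of
radius $r$ traversed once at constant speed, so that $E(h)=a(\Gamma)=\pi r^2$. If
$H^2\pi r^2>\pi$, then neither problem has a solution.
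\end{teo}

The circle suggests that $2\pi/3$ should be replaced by $\pi$ in both parts of
Theorem~\ref{T_Steffen}. To our knowledge this has remained open. Our main result
settles the question for the Dirichlet problem, in every Hadamard manifold and
for variable $H$.

\begin{teo}[Main theorem]\label{T_main}
Let $\varphi\in\cl^{2,\alpha}(\cD,M)$ and $H\in\cl^{0,\alpha}_{\rm loc}(M)$ for
some $\alpha\in(0,1)$, and suppose that $|H|\le H_0$. If
\begin{equation}\label{cond_main}
H_0^2\,E(h)\le\pi,
\end{equation}
then the Dirichlet problem for \eqref{Hsys} has a solution
$u\in\cl^{2,\alpha}(\cD,M)$. With $s=\sqrt{1-H_0^2E(h)/\pi}$, it satisfies
\begin{equation}\label{est_main}
E(u)\le\frac{2E(h)}{1+s},\qquad
\sup_{\D}\dist(u,h)\le\frac{H_0E(h)}{\pi(1+s)}.
\end{equation}
If $H$ is constant, there is at most one solution in $\cl^{2,\alpha}(\cD,M)$ with
$H^2E(u)<2\pi$.
\end{teo}

By Theorem~\ref{T_Heinz} the constant in \eqref{cond_main} cannot be increased.
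Both estimates in \eqref{est_main} are equalities for the conformally
parametrized spherical caps that are not larger than a hemisphere.

For the Plateau problem we obtain a sharp criterion in terms of length.

\begin{teo}\label{T_length}
Suppose that the sectional curvature of $M$ is at most $-c^2\le0$. Let
$H\in\cl^{1,\alpha}_{\rm loc}(M)$ with $|H|\le H_0$, and let $\Gamma\subset M$ be
a smooth oriented Jordan curve of length $L$. If
\begin{equation}\label{cond_length}
(H_0^2-c^2)\,L^2<4\pi^2,
\end{equation}
then the Plateau problem has a solution. If $H_0>c$, the solution can be chosen
with area less than $2\pi/(H_0^2-c^2)$.
\end{teo}

The constant $4\pi^2$ is optimal in every space form of curvature $-c^2$. In
$\R^3$ the condition reads $H_0L<2\pi$, whereas Theorem~\ref{T_Steffen} and the
inequality $4\pi a(\Gamma)\le L^2$ only reach $H_0L<\sqrt{8/3}\,\pi$. Both
theorems apply to the product of a Hadamard surface with $\R$, which is the
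setting of \cite{ASE1} in dimension two. They need no convexity of the boundary,
no monotonicity of $H$ and no bound for $\nabla H$.

One would now expect the Plateau problem to be solvable when
$H_0^2a(\Gamma)<\pi$. In the range of areas covered by the existence theory, this
already fails for constant $H$ and for analytic curves arbitrarily close to the
circle.

\begin{teo}\label{T_non}
Let $M=\R^3$. Let $H_\eps=-(1-\eps^2)$, and let $\Gamma_\eps$ be the oriented
curve
\[
\theta\longmapsto\big((1+\eps\cos2\theta)\cos\theta,\
(1+\eps\cos2\theta)\sin\theta,\ \eps\cos2\theta\big).
\]
Fix $\Lambda<6\pi$. For every sufficiently small $\eps>0$ one has
$H_\eps^2\,a(\Gamma_\eps)<\pi$, but the Plateau problem for $\Gamma_\eps$ and
$H_\eps$ has no solution of area at most $\Lambda$.
\end{teo}

In particular, the second part of Theorem~\ref{T_Steffen} is false with $\pi$ in
place of $2\pi/3$. The sign of $H_\eps$ is reversed by a reflection of the curve.
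We do not know whether $\Gamma_\eps$ spans disks of mean curvature $H_\eps$ and
larger area, and we do not determine the best constant in that part of
Theorem~\ref{T_Steffen}.

Wente and Steffen minimize a functional and control it by the isoperimetric
inequality of the ambient space, which is not an equality on spherical caps. Our
proof of Theorem~\ref{T_main} rests instead on a priori estimates and a
continuity method, as in the theory of graphs. We freeze $H$ as a function on the
disk and observe that the metric $e\,(dx^2+dy^2)$ has curvature at most $H_0^2$,
whatever the derivatives of $H$ are. The \emph{velocity} of a family of solutions
can then be compared, by symmetrization, with that of the family of spherical
caps spanning a circle, and this comparison loses nothing.

The tools are classical. We use Bol's isoperimetric inequality \cite{Bol} and the
rearrangement method of Talenti \cite{Talenti} and Bandle \cite{Bandle}. Bol's
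inequality was applied to conformal surfaces of constant mean curvature by
Ruchert \cite{Ruchert}, for stability and uniqueness, and by L\'opez and Montiel
\cite{LM}, who found a gap in the possible areas of disks spanning a circle. A
gap of this kind is the key to Theorem~\ref{T_length}, whose semicontinuity
argument follows Steffen. Suzuki \cite{Suzuki} used Bol's inequality to continue
a branch of solutions of the Liouville equation.

\section{The a priori estimates}

In this section $H\circ u$ is replaced by a given function $f$ on the disk. We
thus study
\begin{equation}\label{frozen}
\tau(u)=2f\,u_x\times u_y .
\end{equation}
This system is not variational in general, but all our estimates will depend on
$f$ only through $\sup|f|$. For $k\ge0$ we put
\[
I_k(m)=m(4\pi-km).
\]

\begin{lema}[Bol \cite{Bol}; see also \cite{Bandle,Suzuki}]\label{L_Bol}
Let $\lambda\in\cl^2(\D)$ be positive and satisfy
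$\Delta\log\lambda\ge-2k\lambda$, where $k\ge0$. Then, for every Jordan domain
$G\Subset\D$ with piecewise $\cl^1$ boundary,
\begin{equation}\label{bol}
\Big(\int_{\partial G}\sqrt\lambda\Big)^2\ge I_k\Big(\int_G\lambda\Big).
\end{equation}
\end{lema}

If $k\int_\D\lambda\le2\pi$, then \eqref{bol} holds for every open set
$G\Subset\D$ with $\cl^1$ boundary. To see this, fill in the holes of $G$ and use
that $I_k$ is increasing and subadditive on $[0,\int_\D\lambda]$.

Given a solution of \eqref{frozen}, we define a metric connection on $u^*TM$ by
\begin{equation}\label{conn}
\tn_xw=\nabla_xw+f\,u_y\times w,\qquad \tn_yw=\nabla_yw-f\,u_x\times w.
\end{equation}
For $f=1$ and $M=\R^3$ it corresponds to the Levi-Civita connection along the
harmonic map into the unit three-sphere classically associated with $u$.

\begin{lema}\label{L_curv}
Let $u\in\cl^3(\D,M)$ solve \eqref{frozen} with $f\in\cl^1(\D)$. Suppose that the
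sectional curvature of $M$ is at most $-c^2$ and that $f^2-c^2\le k$, where
$k\ge0$. Then $\lambda=e+\delta$ satisfies $\Delta\log\lambda\ge-2k\lambda$ for
every $\delta>0$.
\end{lema}

\begin{proof}
Write $X=u_x$, $Y=u_y$ and $n=X\times Y$. Equation \eqref{frozen} and the symmetry
of $\nabla$ give
\[
P:=\tn_xX=-\tn_yY,\qquad Q:=\tn_xY=\tn_yX.
\]
Let $R$ be the curvature tensor of $M$ and $\widetilde R=\tn_x\tn_y-\tn_y\tn_x$.
Since the cross product is parallel, \eqref{conn} and \eqref{frozen} yield
\begin{align*}
\widetilde Rw&=R(X,Y)w+\big(-\nabla_x(fX)-\nabla_y(fY)+f^2n\big)\times w\\
&=R(X,Y)w-\big(f^2n+f_xX+f_yY\big)\times w.
\end{align*}
The derivatives of $f$ disappear from $\langle\widetilde RY,X\rangle$, because
they multiply triple products of $X$ and $Y$. As
$\esc{n\times Y}{X}=-|n|^2$, we get
\[
\langle\widetilde RY,X\rangle=\esc{R(X,Y)Y}{X}+f^2|n|^2\le k|n|^2\le ke^2.
\]
Now $(\tn_x^2+\tn_y^2)X=-\widetilde RY$ and $(\tn_x^2+\tn_y^2)Y=\widetilde RX$.
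With $S=|P|^2+|Q|^2$ it follows that
\[
\Delta e=2S-2\langle\widetilde RY,X\rangle\ge2S-2ke^2.
\]
Moreover, extending the metric bilinearly, $e_x-ie_y=\esc{X+iY}{P-iQ}$. Hence
$|\nabla e|^2\le2eS\le2\lambda S$, and
\[
\Delta\log\lambda=\frac{\Delta e}{\lambda}-\frac{|\nabla e|^2}{\lambda^2}
\ge-\frac{2ke^2}{\lambda}\ge-2k\lambda.\qedhere
\]
\end{proof}

\begin{obs}\label{R_conf}
If in addition $u$ is conformal and of class $\cl^1(\cD)$, then $\sqrt e$ is the
length element of $u$. Letting $\delta\to0$ in Lemmas~\ref{L_Bol}
and~\ref{L_curv}, and approximating $G$ by $rG$ with $r\uparrow1$, we obtain
\begin{equation}\label{bol_conf}
I_k\big(E(u;G)\big)\le\length(u|_{\partial G})^2
\end{equation}
for every Jordan domain $G\subset\D$ with piecewise $\cl^1$ boundary.
\end{obs}

The next lemma compares a subsolution with the radial solution on a spherical
cap of the same area.

\begin{lema}\label{L_comp}
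Let $\lambda$ be as in Lemma~\ref{L_Bol}, with $A=\int_\D\lambda$ finite and
$kA<2\pi$. Let $\phi\in\cl^0(\cD)$ be nonnegative, zero on $\partial\D$ and of
class $\cl^2$ in $\{\phi>0\}$. If
\[
-\Delta\phi\le2\lambda(k\phi+\sigma)\quad\text{in }\{\phi>0\}
\]
for a constant $\sigma\ge0$, then
\[
\max\phi\le\frac{\sigma A}{2\pi-kA},\qquad
\int_\D\lambda\phi\le\frac{\sigma A^2}{2(2\pi-kA)}.
\]
\end{lema}

\begin{proof}
Let $\mu(r)=\int_{\{\phi>r\}}\lambda$, and let
$\phi^*(m)=\inf\{r\ge0:\mu(r)\le m\}$, $0\le m\le A$, be the decreasing
rearrangement of $\phi$. Put $F(m)=2\int_0^m(k\phi^*+\sigma)$. Almost every
$r\in(0,\max\phi)$ is a regular value, and the divergence theorem and the coarea
formula give, for almost every such $r$,
\[
\int_{\{\phi=r\}}|\nabla\phi|\le F(\mu(r)),\qquad
\int_{\{\phi=r\}}\frac{\lambda}{|\nabla\phi|}\le-\mu'(r).
\]
By the Cauchy--Schwarz inequality and \eqref{bol},
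$I_k(\mu(r))\le F(\mu(r))\,(-\mu'(r))$. We divide by $I_k(\mu(r))$ and integrate
over $0<r<\phi^*(m)$, where $m<\mu(r)\le A$. Since $\mu$ is monotone, this gives
\[
\phi^*\le\mathcal K(k\phi^*+\sigma),\qquad\text{where}\qquad
\mathcal K\xi(m)=\int_m^A\frac{2}{I_k(p)}\int_0^p\xi(q)\,dq\,dp.
\]
The linear operator $\mathcal K$ preserves order. The function
$\psi(m)=(A-m)/(2\pi-kA)$ satisfies
$2\int_0^p(k\psi+1)=I_k(p)/(2\pi-kA)$, and therefore
\[
\psi=\mathcal K(k\psi+1).
\]
As $\phi^*$ is bounded, $\phi^*\le\beta\psi$ for some $\beta\ge0$. Take the least
such $\beta$. If $\beta>\sigma$, then $k\phi^*+\sigma\le\beta'(k\psi+1)$ with
\[
\beta'=\beta-\frac{\beta-\sigma}{1+k\psi(0)}\in[\sigma,\beta).
\]
Applying $\mathcal K$ we get $\phi^*\le\beta'\psi$, a contradiction. Thus
$\phi^*\le\sigma\psi$. The two estimates follow, since $\max\phi=\phi^*(0)$ and
$\int_\D\lambda\phi=\int_0^A\phi^*$.
\end{proof}

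The linearization of \eqref{frozen} at a solution $u$, with $f$ fixed, is
\[
\mathcal Lw=\nabla_x\nabla_xw+\nabla_y\nabla_yw+R(w,u_x)u_x+R(w,u_y)u_y
-2f\left(\nabla_xw\times u_y+u_x\times\nabla_yw\right).
\]

\begin{teo}[Estimate for the linearized operator]\label{T_lin}
Let $f\in\cl^\infty(\cD)$ with $|f|\le t$, and let
$u\in\cl^{2,\alpha}(\cD,M)$ be a solution of \eqref{frozen} whose energy
$E=E(u)$ satisfies $t^2E<2\pi$. Let $w$ be a $\cl^{2,\alpha}$ vector field along
$u$ which vanishes on $\partial\D$.
\begin{enumerate}
\item[\rm(i)] If $|\mathcal Lw|\le2\sigma e$ for a constant $\sigma\ge0$, then
\[
\max|w|\le\frac{\sigma E}{2\pi-t^2E},\qquad
\int_\D e\,|w|\le\frac{\sigma E^2}{2(2\pi-t^2E)}.
\]
\item[\rm(ii)] The operator $\mathcal L$, with zero boundary values, is an
isomorphism from $\cl^{2,\alpha}$ onto $\cl^{0,\alpha}$.
\item[\rm(iii)] $\int_\D\esc{\mathcal Lw}{w}\le0$.
\end{enumerate}
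\end{teo}

\begin{proof}
The map $u$ is smooth in $\D$. We have
\[
\esc{\nabla_xw\times u_y+u_x\times\nabla_yw}{w}
=\esc{\nabla_xw}{u_y\times w}-\esc{\nabla_yw}{u_x\times w}.
\]
Completing the squares and using that $M$ has nonpositive curvature, we find
\begin{equation}\label{bochner}
\begin{split}
\tfrac12\Delta|w|^2
&\ge|\tn w|^2-f^2\left(|u_x\times w|^2+|u_y\times w|^2\right)
+\esc{\mathcal Lw}{w}\\
&\ge\big|\nabla|w|\big|^2-2t^2e\,|w|^2+\esc{\mathcal Lw}{w}.
\end{split}
\end{equation}
The last step is Kato's inequality for the metric connection $\tn$. Let
$\lambda=e+\delta$, with $\delta>0$ so small that $t^2\int_\D\lambda<2\pi$. By
Lemma~\ref{L_curv}, Lemma~\ref{L_comp} applies to $\lambda$ with $k=t^2$.

Under the hypothesis of (i), inequality \eqref{bochner} gives
$-\Delta|w|\le2\lambda(t^2|w|+\sigma)$ where $w\ne0$. We apply
Lemma~\ref{L_comp} and let $\delta\to0$.

Taking $\sigma=0$ shows that $\mathcal L$ is injective. In coordinates it is the
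Laplacian plus terms of lower order, so it has index zero. This proves (ii).

Lemma~\ref{L_comp} with $\sigma=0$, applied to a first eigenfunction, shows that
the first Dirichlet eigenvalue of $-\Delta\phi=\mu\lambda\phi$ is greater than
$2t^2$. Hence $\int|\nabla|w||^2\ge2t^2\int e|w|^2$, and (iii) follows by
integrating \eqref{bochner} over $\D$.
\end{proof}

We now fix $f\in\cl^\infty(\cD)$ with $|f|\le1$ and consider the family of
problems
\begin{equation}\tag{$D_t$}\label{Dt}
\tau(u)=2tf\,u_x\times u_y\ \text{ in }\D,\qquad u=\varphi\ \text{ on }\partial\D.
\end{equation}
By a \emph{branch} we mean a $\cl^1$ curve $t\mapsto u_t\in\cl^{2,\alpha}(\cD,M)$
of solutions of \eqref{Dt}, defined on a subinterval of $[0,1]$, along which
$t^2E(u_t)<2\pi$. Its velocity $w=\partial_tu_t$ vanishes on $\partial\D$ and
satisfies
\begin{equation}\label{velocity}
\mathcal Lw=2f\,u_x\times u_y,\qquad\text{so that}\qquad|\mathcal Lw|\le2e.
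\end{equation}

\begin{teo}[A priori energy and height estimates]\label{T_height}
Suppose that $a:=E(h)\le\pi$, and put
\[
s(t)=\sqrt{1-t^2a/\pi},\qquad\eta(t)=\frac{ta}{\pi(1+s(t))}\qquad(0\le t\le1).
\]
Let $u_t$, $0\le t<T\le1$, be a branch with $u_0=h$. Then, for $0\le t'\le t<T$,
\[
2\pi-t^2E(u_t)\ge2\pi s(t),\qquad E(u_t)\le\frac{2a}{1+s(t)},\qquad
\sup_\D\dist(u_t,u_{t'})\le\eta(t)-\eta(t').
\]
\end{teo}

\begin{proof}
Write $E=E(u_t)$. By \eqref{velocity} and Theorem~\ref{T_lin}(i) with $\sigma=1$,
\[
\frac{dE}{dt}=-\int_\D\esc{\tau(u_t)}{w}\le2t\int_\D e\,|w|
\le\frac{tE^2}{2\pi-t^2E}.
\]
Consequently
\[
\frac{d}{dt}\Big(E-\frac{t^2E^2}{4\pi}\Big)
=\frac{2\pi-t^2E}{2\pi}\,\frac{dE}{dt}-\frac{tE^2}{2\pi}\le0,
\]
and $E-t^2E^2/(4\pi)\le a$. This implies $(2\pi-t^2E)^2\ge4\pi^2s^2$, which is
the first estimate. It also gives $E(1+s)/2\le E\,(1-t^2E/(4\pi))\le a$, which is
the second. Finally, by Theorem~\ref{T_lin}(i),
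\[
|w|\le\frac{E}{2\pi-t^2E}\le\frac{a}{\pi s(1+s)}=\eta'(t),
\]
and the third estimate follows by integration.
\end{proof}

Note that $\eta$ is continuous on the closed interval $[0,1]$, even if $a=\pi$.
This is what allows equality in \eqref{cond_main}. From now on we identify $M$
with $\R^3$ by normal coordinates, and Sobolev norms refer to these coordinates.

\begin{teo}[Global gradient estimate]\label{T_grad}
Let $\omega$ be a modulus of continuity. Let $u_t$ be a branch with
$\sup_\D\dist(u_t,u_{t'})\le\omega(|t-t'|)$, and let $t_0$ be a point of its
interval of definition. Then $\|u_t\|_{W^{2,4}(\D)}$, and hence
$\|u_t\|_{\cl^{1,1/2}(\cD)}$, is bounded by a constant depending only on $M$,
$\omega$ and $\|u_{t_0}\|_{W^{2,4}(\D)}$.
\end{teo}

\begin{proof}
All the maps $u_t$ take values in a fixed compact set. Thus
$|\Delta u_t|\le C|\nabla u_t|^2$ in coordinates, with $C$ independent of $t$ and
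$f$. The difference $v=u_t-u_{t'}$ vanishes on $\partial\D$. The
Calder\'on--Zygmund estimate and the Gagliardo--Nirenberg inequality
$\|\nabla v\|_{L^8}^2\le C\|v\|_{L^\infty}\|v\|_{W^{2,4}}$ give
\[
\|v\|_{W^{2,4}}\le C\|\Delta v\|_{L^4}
\le C_1\|v\|_{L^\infty}\|v\|_{W^{2,4}}+C_1\|\nabla u_{t'}\|_{L^8}^2 .
\]
There is $\delta>0$ such that $C_1\|v\|_{L^\infty}\le1/2$ whenever
$|t-t'|\le\delta$. For such $t$ and $t'$, a bound for $u_{t'}$ in $W^{2,4}$ gives
a bound for $u_t$. Starting from $t_0$, every $t$ is reached in at most
$1+1/\delta$ steps.
\end{proof}

\section{Proof of the existence theorems}

\noindent\textit{Proof of the main theorem (Theorem~\ref{T_main}).}
The case $H_0=0$ is trivial. After scaling the metric we may assume that $H_0=1$,
so that $E(h)\le\pi$.

\smallskip
\emph{Step 1: the frozen problem.} Let $f\in\cl^\infty(\cD)$ with $|f|\le1$. By
Theorem~\ref{T_lin}(ii) and the implicit function theorem, every solution of
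\eqref{Dt} with $t^2E<2\pi$ lies on a locally unique branch. Let $[0,T)$ be the
largest subinterval of $[0,1)$ on which the branch through $h$ is defined, and
suppose that $T<1$. By Theorem~\ref{T_height}, the maps $u_t$ converge uniformly
as $t\uparrow T$. By Theorem~\ref{T_grad} and the Schauder estimates, they
converge in $\cl^{2,\alpha}$ to a solution $u_T$. Since
$2\pi-T^2E(u_T)\ge2\pi s(T)>0$, the branch extends past $T$, a contradiction.

So the branch, which we denote by $u_t^f$, exists for $0\le t<1$. It satisfies the
estimates of Theorem~\ref{T_height}, and it is bounded in $W^{2,4}$ independently
of $t$ and $f$. For fixed $t<1$, the implicit function theorem along the compact
arc $\{u_{t'}^f:0\le t'\le t\}$ shows that $u_t^f$ depends continuously on $f$ in
the $\cl^{0,\alpha}$ norm.

\smallskip
\emph{Step 2: the fixed point.} Let
$\mathcal B=\{g\in\cl^0(\cD):|g|\le1\}$. For $g\in\mathcal B$, extend $g$ to the
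plane by making it constant along rays outside $\D$, and let $S_jg$ be the
mollification of this extension at scale $1/j$. Then $|S_jg|\le1$. Choose
$t_j\uparrow1$. By Step~1 the map
\[
\mathcal B\to\mathcal B,\qquad g\longmapsto H\circ u_{t_j}^{S_jg}
\]
is continuous and has relatively compact image. By Schauder's theorem it has a
fixed point $g_j$. A subsequence of the corresponding maps
$u_j=u_{t_j}^{S_jg_j}$ converges, weakly in $W^{2,4}$ and strongly in $\cl^1$, to
a map $u$. Then $g_j=H\circ u_j$, and hence also $S_jg_j$, converges uniformly to
$H\circ u$. So $u$ solves the Dirichlet problem for \eqref{Hsys}. It belongs to
$\cl^{2,\alpha}(\cD,M)$ by Schauder theory, and \eqref{est_main} is the limit of
the estimates of Theorem~\ref{T_height}.

\smallskip
\emph{Step 3: uniqueness.} Let $H\ne0$ be constant. After scaling, $H=\pm1$, and
we take $f=H$. A solution $u$ with $E(u)<2\pi$ lies on a branch with $u_1=u$,
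which we continue towards $t=0$. By \eqref{velocity} we have
$\tau(u_t)=t\mathcal Lw$, so Theorem~\ref{T_lin}(iii) gives
\[
\frac{d}{dt}E(u_t)=-t\int_\D\esc{\mathcal Lw}{w}\ge0.
\]
Thus $t^2E(u_t)\le E(u)<2\pi$ for $t\le1$, and $|w|$ is uniformly bounded by
Theorem~\ref{T_lin}(i). By Theorem~\ref{T_grad} and the argument of Step~1, the
branch extends to $t=0$, where it must equal $h$. If two solutions have energy
less than $2\pi$, the set of $t\in[0,1]$ at which their branches agree is open,
closed and contains $0$. Hence the two solutions coincide.
\hfill\qedsymbol

\bigskip

For the Plateau problem we use three known facts.

\begin{enumerate}
\item[(R)] Let $H\in\cl^{1,\alpha}_{\rm loc}$. A bounded conformal weak solution
$u\in W^{1,2}$ of \eqref{Hsys}, whose trace is a continuous monotone
parametrization of a smooth Jordan curve, belongs to $\cl^3(\D)\cap\cl^2(\cD)$.
See \cite{Riviere,MS} for continuity, and \cite{Heinz70} and \cite[Ch.~2]{DHT}
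for higher regularity at the boundary.

\item[(M)] Let $u$ be a conformal solution on a domain $G$, with $|H|\le H_0$. If
$p\in u(G)$, $\rho\le1/H_0$ and $B_\rho(p)$ does not meet $u(\partial G)$, then
the area of $u$ in $B_\rho(p)$ is at least $\rho^2/3$. This is the monotonicity
formula, which holds in $M$ by the Hessian comparison theorem.

\item[(K)] If the sectional curvature is at most $-c^2\le0$, a bounded set of
finite perimeter in $M$ has at most the volume of the ball with the same
perimeter in the space form of curvature $-c^2$. This is Kleiner's theorem
\cite{Kleiner}.
\end{enumerate}

\noindent\textit{Proof of Theorem~\ref{T_length}.}
Increasing $H_0$ if necessary, we may assume that $k=H_0^2-c^2$ is positive and
that \eqref{cond_length} still holds. Let $A_0=2\pi/k$. Then
$I_k(A_0)=4\pi^2/k>L^2$, so there is $A_1\in(A_0,4\pi/k)$ such that
\begin{equation}\label{gap}
I_k>L^2\quad\text{on }[A_0,A_1].
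\end{equation}
By (M) and connectedness, a solution of area at most $A_0$ stays within a distance
of $\Gamma$ that depends only on $H_0$ and $A_0$. Multiplying $H$ by a cutoff
function, we may therefore assume that $H$ has compact support in the interior of
a closed geodesic ball $B\supset\Gamma$ centered at the origin of our coordinates.

Choose a two-form $\Omega$ of class $\cl^1$ with $d\Omega=2H\,d{\rm vol}$, and for
bounded maps $u\in W^{1,2}$ set $V(u)=\int_\D u^*\Omega$. The Euler--Lagrange
system of $E+V$ is \eqref{Hsys}.

\smallskip
\emph{Step 1: an isoperimetric estimate.} Suppose that two such maps $u$ and $v$
have the same trace and agree outside a measurable set $G$. We claim that
\begin{equation}\label{iso}
|V(u)-V(v)|\le E(u;G)+E(v;G)
\quad\text{if the right-hand side is at most }4\pi/k.
\end{equation}
The difference of the currents carried by $u$ and $v$ is an integral two-cycle of
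mass at most $E(u;G)+E(v;G)$. It is the boundary of an integer-valued $BV$
function $\vartheta$ with compact support, and
$V(u)-V(v)=\int2H\vartheta$. The perimeters of the sets $\{\vartheta\ge i\}$ and
$\{\vartheta\le-i\}$, $i\ge1$, add up to the mass of the cycle. In the space form
of curvature $-c^2$, a sphere of area $P$ has mean curvature $\sqrt{c^2+4\pi/P}$,
which is at least $H_0$ if $P\le4\pi/k$. Integrating along concentric spheres, we
see that such a sphere encloses volume at most $P/(2H_0)$. Now \eqref{iso} follows
from (K), applied to each of the sets above.

\smallskip
\emph{Step 2: a penalized problem.} Let $\mathcal C$ be the class of bounded maps
$u\in W^{1,2}(\D,M)$ with $E(u)\le A_1$ whose trace is a continuous, monotone,
orientation-preserving parametrization of $\Gamma$. The least area disk $u_0$ of
Douglas and Morrey \cite{Morrey} belongs to $\mathcal C$. Indeed,
\eqref{bol_conf} with $k=0$ gives $E(u_0)\le L^2/(4\pi)<A_0$. We minimize over
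$\mathcal C$ the functional
\[
\mathcal F(u)=\Phi(E(u))+V(u),\qquad\Phi(r)=r+\kappa\,(r-A_0)_+^2,
\]
where $\kappa$ is a large constant.

The nearest point projection onto $B$ does not increase $E$. It does not change
$V$, because the geodesic homotopy from a map to its projection moves only points
where $H=0$. So it is enough to consider maps with values in $B$. For these
$|V|\le CA_1$, and we can fix $\kappa$ so large that $E(u)=A_1$ implies
$\mathcal F(u)>\mathcal F(u_0)$.

Let $u_j$ be a minimizing sequence with values in $B$, normalized by a three-point
condition. After passing to a subsequence, $u_j\to u$ weakly in $W^{1,2}$ and
almost everywhere, $E(u_j)\to E_\infty$ and $V(u_j)\to V_\infty$. The traces
converge uniformly by the Courant--Lebesgue lemma. Hence $u\in\mathcal C$.

Put $v_j=u_j-u$, in coordinates. There are numbers $\delta_j\to0$ such that
$|v_j|<\delta_j$ on $\partial\D$, the measure of $G_j=\{|v_j|>\delta_j\}$ tends
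to zero, and
\[
\int_{\{\delta_j<|v_j|<2\delta_j\}}|\nabla v_j|^2\longrightarrow0 .
\]
To find them, first choose $\delta_j'\to0$ with the first two properties. Then
apply the pigeonhole principle to the dyadic intervals between $\delta_j'$ and
$\sqrt{\delta_j'}$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to
$0$ on $[2,\infty)$, and set
\[
\tilde u_j=u+\chi(|v_j|/\delta_j)\,v_j.
\]
Then $\tilde u_j=u_j$ outside $G_j$ and on $\partial\D$, and
$E(\tilde u_j;G_j)\to0$. Moreover $|\tilde u_j-u|\le2\delta_j$. The homotopy
formula for the affine homotopy between $u$ and $\tilde u_j$ gives
\[
|V(\tilde u_j)-V(u)|\le C\delta_j\big(E(u)+E(\tilde u_j)+L\big)\longrightarrow0.
\]
Since the measure of $G_j$ tends to zero,
$\liminf E(u_j;\D\setminus G_j)\ge E(u)$. Applying \eqref{iso} to $u_j$ and
$\tilde u_j$, which is allowed for large $j$ because $A_1<4\pi/k$, we obtain
\[
V(u)\le V_\infty+\limsup E(u_j;G_j)\le V_\infty+E_\infty-E(u).
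\]
As $\Phi'\ge1$, it follows that $\mathcal F(u)\le\Phi(E_\infty)+V_\infty$. So $u$
is a minimizer, and $E(u)<A_1$ by the choice of $\kappa$.

\smallskip
\emph{Step 3: the penalty is inactive.} Since $E(u)<A_1$, all small variations of
$u$ are admissible. The functional $V$ is invariant under reparametrization, so
inner variations show that $u$ is conformal. Outer variations show that $u$ is a
weak solution of
\[
\tau(u)=\frac{2H(u)}{\Phi'(E(u))}\,u_x\times u_y.
\]
Thus $u$ is regular by (R), and its mean curvature is at most $H_0$ in absolute
value. By \eqref{bol_conf}, $I_k(E(u))\le L^2$. In view of \eqref{gap} this forces
$E(u)<A_0$. Hence $\Phi'(E(u))=1$, and $u$ is the required solution.
\hfill\qedsymbol

\begin{obs}\label{R_sharp}
We recall why the constants are optimal. Let $H$ be constant and let $Z$ be a
Killing field. Every solution of \eqref{Hsys} of class $\cl^1(\cD)$ satisfies the
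flux formula
\begin{equation}\label{flux}
\int_{\partial\D}\esc{u_r}{Z}\,d\theta=2H\int_\D\esc{u_x\times u_y}{Z},
\end{equation}
and the right-hand side depends only on the boundary curve. Take a circle of
radius $\rho$ in a space form, and let $Z$ generate the translations along its
axis. For a conformal solution $|u_r|=|u_\theta|$, so \eqref{flux} gives
$|H|\le c\coth(c\rho)$, or $|H|\le1/\rho$ if $c=0$. This is the inequality
$(H^2-c^2)L^2\le4\pi^2$. For the Dirichlet problem in $\R^3$, the function
$\esc{u_x-iu_y}{u_x-iu_y}$ is holomorphic. Hence
$\int_{\partial\D}|u_r|^2=\int_{\partial\D}|u_\theta|^2=2\pi\rho^2$, and
\eqref{flux} again gives $|H|\le1/\rho$.
\end{obs}

\section{Proof of the non-existence theorem}

\noindent\textit{Proof of Theorem~\ref{T_non}.}
The horizontal projection of $\Gamma_\eps$ is the curve $r=1+\eps\cos2\theta$. Its
length and the area it encloses are
\[
\ell_\eps=2\pi+2\pi\eps^2+O(\eps^3),\qquad
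\mathcal A_\eps=\pi+\tfrac\pi2\eps^2.
\]
Over the enclosed region, the graph of
$\eps r^2\cos2\theta/(1+\eps\cos2\theta)^2$ spans $\Gamma_\eps$. Since
$\int_\D|\nabla(r^2\cos2\theta)|^2=2\pi$, we get
\[
a(\Gamma_\eps)\le\pi\left(1+\tfrac32\eps^2\right)+O(\eps^3),\qquad
H_\eps^2\,a(\Gamma_\eps)\le\pi\left(1-\tfrac12\eps^2\right)+O(\eps^3).
\]
This proves the first assertion.

Let $u$ be a solution of the Plateau problem for $\Gamma_\eps$ and $H_\eps$, where
$\eps\ge0$ is small, and let $N=(N_1,N_2,N_3)$ be the unit normal in the direction
of $u_x\times u_y$. Let $\nu$ be the outward unit normal of the projected curve
and $d\ell$ its length element. Since $u_r=u_\theta\times N$, the flux formula
\eqref{flux} for the vertical translations reads
\begin{equation}\label{flux2}
2|H_\eps|\mathcal A_\eps=\int\esc{N}{\nu}\,d\ell .
\end{equation}
As $\esc{N}{\nu}\le1-N_3^2/2$, it follows that
\begin{equation}\label{deficit}
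\frac12\int N_3^2\,d\ell\le\ell_\eps-2|H_\eps|\mathcal A_\eps
=3\pi\eps^2+O(\eps^3).
\end{equation}
Suppose now, for a contradiction, that there are solutions $u_j$ with
$E(u_j)\le\Lambda$ for a sequence of positive numbers $\eps_j\to0$.

\smallskip
\emph{Step 1: solutions for the circle.} Let $\eps=0$. Then \eqref{flux2} forces
$N=\nu=u$ along $\partial\D$, away from the branch points. So the boundary is a
line of curvature, and its principal curvature equals the mean curvature. The Hopf
differential is holomorphic and vanishes on a boundary arc, hence identically.
Thus $u=N$ is a holomorphic map into the unit sphere, which sends $\partial\D$
once around the equator. It covers the lower hemisphere $d\ge0$ times and the
upper one $d+1$ times, and its area is $2\pi+4\pi d$.

\smallskip
\emph{Step 2: convergence to the hemisphere.} Normalize the maps $u_j$ by a
three-point condition. They are uniformly bounded by (M). By the
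Courant--Lebesgue lemma their boundary values are equicontinuous, and there is a
function $b(\delta)\to0$, as $\delta\to0$, with the following property. For every
$j$ and every $z\in\cD$ there is $\rho\in(\delta,\sqrt\delta)$ such that the
domain $G=\D\cap B_\rho(z)$ satisfies $\length(u_j|_{\partial G})\le b(\delta)$.
By \eqref{bol_conf} with $k=1$,
\[
\text{either}\quad E(u_j;G)\le b(\delta)^2
\quad\text{or}\quad E(u_j;G)\ge4\pi-b(\delta)^2 .
\]
Pass to a subsequence along which the measures $e(u_j)\,dx\,dy$ converge on
$\cD$, and let $\Sigma$ be the set of atoms of the limit. Each atom has mass at
least $4\pi$. Near a point outside $\Sigma$ the first alternative holds for small
$\delta$ and large $j$, and then $u_j(G)$ has diameter $O(b(\delta))$ by (M). So
the maps $u_j$ are locally equicontinuous on $\cD\setminus\Sigma$.

For solutions of $|\Delta u|\le C|\nabla u|^2$ with small oscillation there are
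interior $W^{2,p}$ estimates \cite[Ch.~2]{DHT}. They also apply at the boundary.
Indeed, in Fermi coordinates around $\Gamma_{\eps_j}$ the two normal components of
$u_j$ vanish on $\partial\D$, and by conformality the third has zero normal
derivative, so that $u_j$ can be reflected. Together with the Schauder estimates
for the Dirichlet and Neumann problems, this shows that a subsequence converges in
$\cl^2_{\rm loc}(\cD\setminus\Sigma)$.

The limit $u$ is bounded, conformal and of finite energy, and its trace is the
uniform limit of the traces. Points have zero capacity, so $u$ is a weak solution
in all of $\D$. By (R) it solves the Plateau problem for $\eps=0$. Step~1 now gives
\[
2\pi+4\pi d+4\pi\,\#\Sigma\le\Lambda<6\pi .
\]
Therefore $d=0$ and $\Sigma=\emptyset$. In other words, $u_j$ converges in
$\cl^2(\cD)$ to a diffeomorphism onto the closed upper unit hemisphere $S_+$.

\smallskip
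\emph{Step 3: linearization.} For large $j$ the surface $u_j(\cD)$ is a radial
graph $\{(1+w_j(p))\,p\}$ over a domain of the unit sphere, with
$\|w_j\|_{\cl^2}\to0$. These domains are bounded by the radial projections of
$\Gamma_{\eps_j}$, so they converge smoothly to $S_+$. On their boundaries
$w_j=\eps_j\cos2\theta+O(\eps_j^2)$, also after differentiating in $\theta$. The
mean curvature equation can be written as a linear equation
$\mathcal L_jw_j=2\eps_j^2$, where the coefficients of $\mathcal L_j$ converge
uniformly to those of $\Delta_{S^2}+2$.

Let $m_j=\max\{\eps_j,\sup|w_j|\}$. By the $W^{2,p}$ estimates we may assume that
$\eps_j/m_j\to\beta\in[0,1]$ and that $w_j/m_j$ converges in $\cl^1$, up to the
boundary, to a function $W$ with
\[
\Delta_{S^2}W+2W=0\ \text{ in }S_+,\qquad W=\beta\cos2\theta\ \text{ on }\partial S_+ .
\]
Let $\phi$ be the distance from the north pole. The solutions with zero boundary
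values are the multiples of $\cos\phi$, so
\[
W=\beta\tan^2(\phi/2)\left(1+\tfrac12\cos\phi\right)\cos2\theta+\gamma\cos\phi
\]
for some constant $\gamma$. On the equator,
$\partial_\phi W=\frac32\beta\cos2\theta-\gamma$.

The normal of the radial graph is the unit vector in the direction of
$p-\nabla w_j/(1+w_j)$. On the boundary $p_3=\eps_j\cos2\theta+O(\eps_j^2)$.
Hence, uniformly in $\theta$,
\[
\frac{N_3}{m_j}\longrightarrow\beta\cos2\theta+\partial_\phi W
=\tfrac52\beta\cos2\theta-\gamma .
\]
Dividing \eqref{deficit} by $m_j^2$ and passing to the limit, we obtain
\[
\tfrac{25}{8}\pi\beta^2+\pi\gamma^2\le3\pi\beta^2 .
\]
So $\beta=\gamma=0$ and $W=0$. But $\beta=0$ means that $m_j=\sup|w_j|$ for large
$j$, and then $\sup|W|=1$. This contradiction completes the proof.
\hfill\qedsymbol

\begin{obs}
The value $6\pi$ is the area of a unit hemisphere together with one unit sphere.
From that value on, Step~2 would have to allow for bubbles and for branched
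coverings of the sphere, and our argument gives no conclusion.
\end{obs}

\end{document}
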